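\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\OO{\mathcal O}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\E{\mathcal E}
\def\K{\mathcal K}
\def\V{\mathcal V}
\def\LL{\mathcal L}
\def\AA{\mathcal A}
\def\B{\mathbb B}
\def\MM{\mathfrak M}
\def\l{{\underline l}}
\def\Db{\mathrm D^b}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Critical sets of cohomological rank functions}
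\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that cohomological rank functions on abelian varieties of dimension at most four are locally polynomial outside a closed set of Lebesgue measure zero, and that this fails in every dimension at least five. We also show that a real number is a critical point of some cohomological rank function if and only if it is not a Liouville number. Uncountable critical sets occur already in dimension three.
\end{abstract}

\maketitle
\setlength{\parskip}{.06in}

\section*{Introduction}

Let $(A,\l)$ be a polarized abelian variety of dimension $g$ over an algebraically closed field of characteristic zero. Extending a construction of Barja, Pardini and Stoppino \cite{bps}, Jiang and Pareschi \cite{jp} attach to an object $\F\in\Db(A)$ its \emph{cohomological rank functions} $h^i_\F(x)$, the generic dimensions of the cohomology of $\F$ twisted by $x\l$. By their main theorem, these functions extend continuously to $\mathbb R$ and are given by a polynomial on some interval on each side of every rational number. The points near which $h^i_\F$ is not a polynomial (equivalently, is not smooth) are called \emph{critical}. They form a closed, nowhere dense set $S^i_\F$, which was expected to be finite \cite[Remark 2.8 and \S4]{jp}.

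For abelian surfaces, where the functions are governed by Bridgeland stability \cite{lr}, this expectation was recently confirmed by Lahoz \cite{lahoz} and Polishchuk \cite{pol}. Lahoz shows moreover that the critical points are rational or quadratic. On the other hand Huang, Jiang, Lahoz and Yang \cite[Theorem 1.5]{hjly} found a sheaf on an abelian threefold with a sequence of rational critical points converging to a quadratic irrational. These results leave open how large $S^i_\F$ can be, and which numbers it can contain. Our first result determines the dimensions in which local polynomiality holds almost everywhere. Throughout, $E$ is an arbitrary elliptic curve and $E^g$ carries the product principal polarization.

\begin{theoremalpha}\label{A}
\emph{(1)} If $g\le 4$, then $S^i_\F$ has Lebesgue measure zero for all $(A,\l)$, $\F$ and $i$.

\noindent\emph{(2)} Let $g\ge5$. For every bounded interval $J$ and every $\epsilon>0$ there is a reflexive sheaf $\F$ on $E^g$ such that $J\smallsetminus S^0_\F$ has measure less than $\epsilon$.
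\end{theoremalpha}

The second result identifies the numbers that occur. For $\kappa\ge2$ and $\rho>0$ let
\[D(\kappa,\rho)=\{x\in\mathbb R\ :\ |x-a/q|\ge\rho\, q^{-\kappa}\ \text{ for all integers $a$ and $q\geq1$}\}.\]
A \emph{Liouville number} is an irrational number lying in none of these sets. A \emph{corner} of a function is a point where it is not differentiable.

\begin{theoremalpha}\label{B}
A real number is a critical point of some cohomological rank function if and only if it is not a Liouville number. More precisely:

\noindent\emph{(1)} If $g\ge2$, every irrational point of $S^i_\F$ lies in $D(g^g,\rho)$ for some $\rho>0$.

\noindent\emph{(2)} Let $g\ge5$, $2\le\kappa<1+g/4$, $\rho>0$, and let $J$ be a bounded interval. There is a reflexive sheaf $\F$ on $E^g$ such that every point of $D(\kappa,\rho)\cap J$ is a limit of corners of $h^0_\F$.
\end{theoremalpha}

For instance $\pi$ is a critical point, and the number $e$ is one already on $E^5$. In dimensions three and four the critical set, although of measure zero, can still be large.

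\begin{theoremalpha}\label{C}
There is a reflexive sheaf $\F$ on $E^3$ such that $S^0_\F$ has Hausdorff dimension at least $1/2$, and one on $E^4$ such that $S^0_\F$ has Hausdorff dimension $1$.
\end{theoremalpha}

We do not know the optimal exponent in Theorem \ref{B}, nor whether such examples exist on simple abelian varieties.

\noindent\textbf{The upper bounds.} Theorems \ref{A}(1) and \ref{B}(1) follow from an effective form of the theorem of Jiang and Pareschi (Proposition \ref{effective}). As in their work, polynomiality near a rational number comes from Serre vanishing for a Fourier--Mukai transform. The new point is that the regularity of the relevant sheaf is bounded in terms of a second difference of the rank function, independently of the rank of the sheaf.

\noindent\textbf{The examples.} Our sheaves are kernels of matrices of size $2^w$ with entries in the endomorphism algebra of a fixed bundle on $E^g$. An element $\gamma\in\mathrm{SL}_2(\mathbb Z)$ with entries of size $2^\tau$ produces a small copy of a given rank function. In realizing this copy, about $\tau$ bits of the matrix index can be stored in the cohomology of each factor $E$ (Section 3). Reading one factor at a time costs $2\tau$ bits, and specifying $\gamma$ costs $2\tau$ more. Thus for $g\ge5$ all the copies together are described by a matrix smaller than the original one. To iterate indefinitely we apply this to a universal matrix, built from Turing machines (Sections 4 and 5). The examples are obtained in Section 6.

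The use of self-simulation goes back to Kleene's recursion theorem. It is modelled on the fixed-point tilings of Durand, Romashchenko and Shen \cite{drs} and on the recursive compression of \cite{mip}. Turing machines were encoded in the kernels of operators, in the context of $\ell^2$-Betti numbers, by Grabowski \cite{grab}. No result of these three papers is used.

\section{Notation and background material}

The ground field $k$ is algebraically closed of characteristic zero. We denote by $L$ a line bundle representing $\l$, by $\mu_q$ the multiplication by $q$ on $A$, and by $P_\beta$ the line bundle corresponding to $\beta\in\widehat A$. We put $\OO(1)=L^3$. Logarithms are in base $2$, and $C$ denotes a positive constant which may change from line to line. We will use the following facts.

\noindent - \emph{Semihomogeneous bundles} (\cite{mukai1}). A \emph{bundle of slope} $x\in\mathbb Q$ will always mean a semihomogeneous vector bundle $V$ with $c_1(V)/\rk V=x\l$. On an elliptic curve these are the semistable bundles of slope $x$. Such bundles are preserved by duals, tensor products, and direct and inverse images under isogenies, and they have no higher cohomology if $x>0$. One has
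\begin{equation}\label{formula}
h^i_\F(x)=\min_V\ \frac{h^i(\F\otimes V)}{\rk V},
\end{equation}
where $V$ runs over the bundles of slope $x$. The minimum is attained by a general $\mathrm{Pic}^0$-twist of any such $V$ \cite[Proposition 2.2 and Remark 2.4]{ap}.

\noindent - \emph{The action of $\mathrm{SL}_2(\mathbb Z)$} (\cite[\S3]{mukai2}). Assume that $\l$ is principal. The Fourier--Mukai transform and the functor $\otimes L$ act on slopes by $y\mapsto-1/y$ and $y\mapsto y+1$. Given $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb Z)$, any word in these functors representing $\gamma$ gives, after a shift, an autoequivalence $\Phi_\gamma$ with the following properties. If $cy+d>0$, it maps the bundles of slope $y$ bijectively onto those of slope $\gamma(y)$. If $c>0$ and $cy+d<0$, the functor $\Phi_\gamma[g]$ does so. In both cases ranks are multiplied by $|cy+d|^g$.

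\noindent - \emph{Convexity} (compare \cite[Theorem 4.2]{bps}, \cite[Appendix A]{hjly}). Let $\G=[\E^0\to\E^1]$ be a complex of vector bundles in degrees $0,1$. The functor $K(X)=H^0(\G\otimes X)$ is left exact on coherent sheaves. If $s_1,s_2\in H^0(\OO(e))$ form a regular sequence and $X$ is a vector bundle, we get an exact sequence
\begin{equation}\label{koszul}
0\to K(X(-2e))\to K(X(-e))^{\oplus2}\to K(X)\to\overline K(X)\to0,
\end{equation}
which defines $\overline K(X)$. Thus $\dim\overline K(X)$ is a second difference of $j\mapsto\dim K(X(j))$. Applying this on the covers $\mu_q$ shows that $h^0_\G$, which is also the function $h^0$ of the kernel of $\E^0\to\E^1$, is convex.

\noindent - \emph{Castelnuovo--Mumford regularity.} If a sheaf $\K$ on $A$ is $m$-regular, the kernel of the surjection $H^0(\K(m))\otimes\OO(-m)\to\K$ is $(m+g+1)$-regular \cite[Lemma 3.1]{arapura}. Hence $\K$ has a resolution whose $i$-th term is a sum of copies of $\OO(-m-i(g+1))$. It follows that $\K\otimes T$ has no higher cohomology if $T$ is a bundle of slope $>3(m+g^2+g)$, or if $T=X(e)$ with $X$ an $m'$-regular vector bundle and $e\ge m+m'+g^2+g$.

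We also use Mumford's lemma \cite[Lecture 14]{mumford}: if $Y\in|\OO(1)|$ contains no associated point of $\K$ and $\K|_Y$ is $m$-regular, then $\K$ is $(m+1+h^1(\K(m)))$-regular.

\section{Effective polynomiality at rational points}

In this section we prove Theorems \ref{A}(1) and \ref{B}(1). We keep the notation of (\ref{koszul}).

\begin{lemma}\label{socle}
For every $n$ there are positive integers $e,C$, depending only on $(A,L,n)$, with the following property. Let $\G$ be any complex of vector bundles in degrees $0,1$, and let $X$ be a vector bundle such that $X$ and $X^\vee$ are $n$-regular. Then
\[N(X):=\ker\bigl((s_1,s_2):H^1(\G\otimes X)\to H^1(\G\otimes X(e))^{\oplus2}\bigr)\]
satisfies $\dim N(X)\le C\,h^0(X^\vee(n))\,\max_{|j|\le C}\dim\overline K(\OO(j))$.
\end{lemma}

\begin{proof}
Dualizing the resolution of $X^\vee$ recalled above, we obtain exact sequences of vector bundles
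\[0\to X_i\to V_i\to X_{i+1}\to0\qquad(i=0,1,2),\qquad X_0=X.\]
Here $V_i$ is a sum of at most $C\,h^0(X^\vee(n))$ copies of $\OO(n+i(g+1))$, and the $X_i^\vee$ have regularity bounded in terms of $n$. So for $e$ large in terms of $n$,
\[\Ext^1(X_1(-e),X_0)=\Ext^1(X_2(-e),V_0)=\Ext^1(X_3(-e),V_1)=0.\]
Let $\partial$ be the differential of $V_0\to V_1\to V_2$ and let $s\in H^0(\OO(e))$. By the first two vanishings, $s:X_1(-e)\to X_1$ lifts to $V_0$, and the lift extends to a map $h:V_1(-e)\to V_0$. Then $s-\partial h$ factors through $X_2(-e)$. By the third vanishing there is $h':V_2(-e)\to V_1$ with
\begin{equation}\label{homotopy}
s=\partial h+h'\partial\ :\ V_1(-e)\to V_1.
\end{equation}

The kernel of $H^1(\G\otimes X)\to H^1(\G\otimes V_0)$ is the middle homology of $K(V_0)\to K(V_1)\to K(V_2)$. We claim that it is a subquotient of $\overline K(V_1)$, that is, that every cycle of the form $z=s_1z_1+s_2z_2$ is a boundary. By (\ref{koszul}) we have $\partial z_2=s_1y$ for some $y$. By (\ref{homotopy}) for $s_2$, the cycle $z$ is homologous to $s_1z'$, where $z'=z_1+h'y$. Since $s_1$ is injective, $z'$ is a cycle. Then $s_1z'$ is a boundary by (\ref{homotopy}) for $s_1$, which proves the claim.

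Therefore $\dim N(X)\le\dim\overline K(V_1)+\dim N(V_0)$. Let $\mathcal I$ be the ideal generated by $s_1,s_2$. By its Koszul resolution, $N(V_0)$ is the cokernel of $K(V_0(e))^{\oplus2}\to K(\mathcal I\otimes V_0(2e))$. This is a subspace of $\overline K(V_0(2e))$, and the Lemma follows.
\end{proof}

\begin{proposition}\label{effective}
Assume that $\l$ is principal. Let $\G=[\E^0\to\E^1]$, where $\E^j$ is a sum of copies of $L^{k_j}$, and let $f=h^0_\G$. Let $J$ be a compact interval on which $x+k_0$ and $x+k_1$ are positive. There is a constant $C$ such that, for every reduced fraction $r=a/q\in J$, the function $f$ is a polynomial on
\[\Bigl[\,r-\frac1{Cq^2(1+\Omega)^\nu}\,,\ r\Bigr],\]
where $\nu=1+g+\dots+g^{g-1}$ and $\Omega=q^g\bigl(f(r+Cq^{-2})-2f(r)+f(r-Cq^{-2})\bigr)$.
\end{proposition}

\begin{proof}
All constants below are independent of $r$. Note that $\Omega$ increases with $C$, by convexity. Choose $\gamma=\left(\begin{smallmatrix}a&b\\q&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb Z)$ with $0\le d<q$, and put $\Phi=\Phi_\gamma$. We have
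\[\gamma(y)=r-\frac1{q(qy+d)}.\]
If $V$ is a bundle of slope $<r$, then $\Phi^{-1}V$ is a bundle. If the slope is $>r$, then $\Phi^{-1}V$ is a bundle placed in degree $-g$.

Replace $\G$ by a general $\mathrm{Pic}^0$-twist and put $\widetilde\G=\mu_q^*\G\otimes L^{aq}$. Then $h^0(\widetilde\G(j))=q^{2g}f(r+3jq^{-2})$ for $j$ in any prescribed finite set. By convexity, the maximum appearing in Lemma \ref{socle}, for $\widetilde\G$ and $n=g+1$, is at most $q^g\Omega$.

For $\beta\in\widehat A[q]$, apply $\E\mapsto(\Phi^{-1}(\E^\vee))^\vee$ to the two terms of $\G\otimes P_\beta$. This gives a complex of vector bundles $\G'_\beta$ in degrees $0,1$ such that, functorially in $T\in\Db(A)$,
\[H^*(\G\otimes P_\beta\otimes\Phi T)=H^*(\G'_\beta\otimes T).\]
Let $\K_\beta=\mathcal H^0(\G'_\beta)$. Cut $A$ by general members of $|\OO(1)|$ to obtain a flag $Y_0\subset\dots\subset Y_g=A$. For all $\beta$ and $j$ we then have $\K_\beta|_{Y_j}=\mathcal H^0(\G'_\beta|_{Y_j})$, and $Y_{j-1}$ contains no associated point of this sheaf. We claim that for $Y=Y_j$, $j\ge1$, and $m\ge g+1$,
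\begin{equation}\label{claim}
\sum_{\beta\in\widehat A[q]}h^1(\K_\beta|_Y(m))\le C_1\,q^{2g}m^g\,\Omega.
\end{equation}

Let $X=\Phi(\OO_Y(m))$. The Koszul complex of $Y$ gives a finite left resolution of $X$ by bundles of slopes in $[r-q^{-2},r)$ and of ranks at most $Cq^gm^g$. For every bundle $V$ of slope $>r$ we have $\Ext^{>0}(X,V)=0$, because $\Phi^{-1}V$ lies in degree $-g$. Taking for $V$ a high power of $L$, we see that $X^\vee$, like $X$, lies in degrees $\le0$. Hence $X$ is a vector bundle.

Put $\widetilde X=\mu_q^*X\otimes L^{-aq}$. For $i\ge1$, the resolution shows that $\widetilde X(i)$ has no higher cohomology. The vanishing above, with $V=\mu_{q*}L^{aq+3i}$, shows the same for $\widetilde X^\vee(i)$. Thus $\widetilde X$ and $\widetilde X^\vee$ are $(g+1)$-regular. Computing the Euler characteristic from the resolution gives $h^0(\widetilde X^\vee(g+1))\le Cq^gm^g$. By Lemma \ref{socle}, $\dim N(\widetilde X)\le C_1q^{2g}m^g\Omega$. Now
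\[H^1(\widetilde\G\otimes\widetilde X)=\bigoplus_\beta H^1(\G'_\beta|_Y(m))\ \supset\ \bigoplus_\beta H^1(\K_\beta|_Y(m)),\]
so (\ref{claim}) will follow if $s_1$ and $s_2$ kill the subspace on the right.

On the summand $\beta$, the action of $s_i$ is induced by a morphism $X\to X\otimes V$, where $V=P_\beta^{-1}\otimes\mu_{q*}\OO(e)$ has slope $3eq^{-2}$. As $X\otimes V$ has a left resolution by bundles of slope $>r$, the object $T=\Phi^{-1}(X\otimes V)$ lies in degrees $\le-g$. Hence $\Ext^1(\mathcal C,T)=0$ for every coherent sheaf $\mathcal C$. The corresponding morphism $\OO_Y(m)\to T$ therefore factors through any injection $\OO_Y(m)\to\OO_Y(m')$. Since $H^1(\K_\beta|_Y(m'))=0$ for $m'\gg0$, this proves (\ref{claim}).

Define $m_0=g+1$ and $m_j=m_{j-1}+1+\lceil2gC_1m_{j-1}^g\Omega\rceil$, so that $m_g\le C(1+\Omega)^\nu$. By (\ref{claim}), for each $j$ the inequality
\[h^1(\K_\beta|_{Y_j}(m_{j-1}))\le2gC_1m_{j-1}^g\Omega\]
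fails for at most a fraction $1/(2g)$ of the $\beta$'s. Choose $\beta$ satisfying it for $j=1,\dots,g$. By Mumford's lemma and induction, $\K_\beta|_{Y_j}$ is $m_j$-regular. In particular $\K_\beta\otimes T$ has no higher cohomology for any bundle $T$ of slope $y>3(m_g+g^2+g)$. For such $y$, formula (\ref{formula}) gives
\[f(\gamma(y))=(qy+d)^{-g}\chi_{\K_\beta}(y),\]
where $\chi_{\K_\beta}$ is the Hilbert polynomial with respect to $L$. The right hand side is a polynomial in $(qy+d)^{-1}=q(r-\gamma(y))$. The statement follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A}(1) and \ref{B}(1)]
The polarization $\l$ is the pullback of a principal one under an isogeny. By (\ref{formula}), pushing $\F$ forward does not change its rank functions, so we may assume that $\l$ is principal. Fix a compact interval $J$. Dualizing a resolution of $\F^\vee$, represent $\F$ by a bounded below complex $\E^\bullet$ in which $\E^j$ is a sum of copies of $L^{k_j}$, with $x+k_j>0$ on $J$. Let $f_j$ be the function $h^0$ of $[\E^j\to\E^{j+1}]$. On $J$ we have
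\[h^i_\F=f_i+f_{i-1}-\chi_{\E^{i-1}}.\]
Hence it is enough to consider a function $f$ as in Proposition \ref{effective}.

Since $f$ is convex, $f''$ is a positive measure, and $f''([x-t,x+t])=O(t)$ as $t\to 0$ for almost every $x$. Let $x$ be an irrational interior point of $J$ with this property. There are infinitely many fractions $r=a/q$ with $|x-r|<q^{-2}$, and for them
\[\Omega\le Cq^{g-2}f''([r-Cq^{-2},r+Cq^{-2}])=O(q^{g-4}).\]
If $g\le4$, it follows that $[x-2q^{-2},x+2q^{-2}]$ contains an interval free of critical points whose relative length is bounded below independently of $q$. So $x$ is not a density point of the critical set. Theorem \ref{A}(1) follows from Lebesgue's density theorem.

In general $f$ is locally Lipschitz, so $\Omega=O(q^{g-2})$ uniformly on $J$. For $g\ge2$ we have $2+(g-2)\nu\le g^g$. Hence there is $\rho>0$ such that $h^i_\F$ is a polynomial on $[r-\rho q^{-g^g},r]\cap J$ for all $r=a/q\in J$. The same holds to the right of $r$, because $h^i_\F(x)=h^{g-i}_{\F^\vee}(-x)$. This proves Theorem \ref{B}(1).
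\end{proof}

\section{Linear algebra of bundles on an elliptic curve}

Fix a finitely generated subring $R\subset k$ such that $E$ and its origin $o$ are defined over the fraction field $k_0$ of $R$. The functors $\Phi_\gamma$ on $\Db(E)$ are defined over $k_0$. We put
\[I=(-\tfrac35,\tfrac35),\qquad\sigma_n=\mathrm{sign}(n)\begin{pmatrix}0&-1\\1&n\end{pmatrix}\quad(n\neq0),\qquad \B^u=(k^2)^{\otimes u}.\]
The standard basis of $\B^u$ is indexed by the strings of $u$ bits.

We call $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\mathrm{SL}_2(\mathbb Z)$ \emph{reduced} if $|c|\le d$ and $|\gamma(0)|\le\frac12$, and we write $d(\gamma)=d$. From
\begin{equation}\label{distortion}
\gamma(y)-\gamma(0)=\frac y{d(cy+d)}
\end{equation}
we see that a reduced matrix with $d\ge10$ maps $[-\frac9{10},\frac9{10}]$ into $I$.

Let $Q_1=\Phi_{\sigma_1}^{-1}\OO_E(-5o)$ and $Q_2=\Phi_{\sigma_1}^{-1}\OO_E(-9o)$. They are stable bundles of slopes $-\frac45$ and $-\frac89$. Put $Q=Q_1\oplus Q_2$ and fix a basis $\lambda_1=\mathrm{id},\lambda_2,\dots$ of $\End(Q^\vee)$ defined over $k_0$.

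By a \emph{module} we mean a finite dimensional vector space together with a finite list of operators. Two modules are \emph{equivalent} if they become isomorphic after all the operators of one of them are multiplied by the same nonzero scalar. The main example is
\[M(V)=\Hom(Q,V),\quad\text{with the operators }\lambda_a.\]

\begin{definition}
A \emph{substitution of type} $(u,p,v)$ consists of matrices
\[\delta:\B^u\to\B^{u+1},\qquad\lambda'_1,\lambda'_2,\ldots:\B^u\to\B^u,\qquad\iota:\B^p\otimes\B^u\to\B^v,\]
whose entries are linear forms, with coefficients in $R$, in symbols standing for the operators of a module $M$. It \emph{carries $M$ to $M'$} if:

\noindent(i) $K=\ker\delta\subset\B^u\otimes M$ is preserved by the $\lambda'_a$, and with these operators it is equivalent to $M'$;

\noindent(ii) $\iota:\B^p\otimes K\to\B^v\otimes M$ is injective.
\end{definition}

These conditions depend only on the equivalence class of $M$. One should think of $p$ as the number of bits stored in $M$, and of $u$ and $v$ as costs.

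\begin{lemma}\label{presentation}
Let $H$ be a direct sum of stable bundles with slopes in $I$, equipped with finitely many endomorphisms, all defined over $k_0$. There is $u\le\log\rk H+C$, with $C$ absolute, such that:

\noindent\emph{(a)} Some substitution of type $(u,0,u)$ carries $M(V)$ to $\Hom(H,V)$ for all bundles $V$ of slope in $I$.

\noindent\emph{(b)} Given $f_1,\dots,f_{2^p}\in M(H)$ defined over $k_0$, some substitution of type $(u,p,0)$ does the same for those $V$ for which the map $\Hom(H,V)^{\oplus2^p}\to M(V)$, $(\phi_j)\mapsto\sum\phi_jf_j$, is injective.
\end{lemma}

\begin{proof}
Let $H'$ be the kernel of the evaluation map $Q_1\otimes\Hom(Q_1,H)\to H$. The summands of $(\Phi_{\sigma_1}H)(5o)$ have slopes $\mu>\frac52$. They are globally generated, and the kernels of their evaluation maps are semistable \cite[Theorem 1.2]{butler}, of slopes $-\mu/(\mu-1)>-2$. Twisted by $\OO_E(4o)$, these kernels are globally generated and have no $H^1$.

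Apply $\Phi_{\sigma_1}$ to $Q,H,V$, keeping the same names and forming $H'$ after the transformation. We have just seen that the evaluation map is surjective, that $H'$ is generated by the maps from $Q_2$, and that $\Hom(Q_1,H)\otimes\Hom(Q_2,Q_1)\to\Hom(Q_2,H)$ is surjective. An $\End(Q)$-linear map $\psi:M(H)\to M(V)$ defines a morphism $Q_1\otimes\Hom(Q_1,H)\to V$, which kills the image of every map $Q_2\to H'$. This morphism descends to a unique map $H\to V$, which induces $\psi$. Therefore
\[\Hom(H,V)=\Hom_{\End(Q)}(M(H),M(V)).\]

Choose a $k_0$-basis of $M(H)$. It has $m\le C\rk H$ elements, and it identifies $\Hom(H,V)$ with the subspace of $M(V)^{\oplus m}$ cut out by the $m\dim\End(Q)$ equations expressing linearity. Take $u$ minimal with $2^u\ge m\dim\End(Q)$. Let $\delta$ consist of these equations and of the vanishing of the $2^u-m$ extra coordinates. The endomorphisms of $H$, and the maps $\phi\mapsto\phi f_j$, are given by matrices over $k_0$, multiplied by $\lambda_1$. In (a) take for $\iota$ the identity. Finally clear denominators, using the same factor for all the $\lambda'_a$.
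\end{proof}

\begin{lemma}\label{short}
There is a constant $C$ such that, for every reduced $\gamma$ with $d=d(\gamma)\ge C$, some substitution of type $(u,p,0)$ with
\[u\le\log d+C,\qquad\log d-C\le p\le\log d\]
carries $M(\Phi_\gamma V)$ to $M(V)$ for all bundles $V$ of slope in $I$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{presentation}(b) to $H=\Phi_\gamma Q$. Its rank is at most $28d$, and $\Hom(H,\Phi_\gamma V)=M(V)$. It remains to find the maps $f_j$.

Let $\Theta$ be the autoequivalence attached to $\left(\begin{smallmatrix}-1&1\\-4&3\end{smallmatrix}\right)$. It takes bundles of slope $<\frac34$ to bundles, and hence $\Theta\Phi_\gamma^{-1}$ takes bundles of slope $<\gamma(\frac34)$ to bundles. So $N_i=(\Theta Q_i)^\vee$ and $W=(\Theta\Phi_\gamma^{-1}Q_1)^\vee$ are stable bundles. The ranks of $N_1,N_2$ are $31,59$. Every point of $I$ exceeds $-\frac45$ by more than $\frac15$, so
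\[\rk W=5(4d+3c)\bigl(\gamma(\tfrac34)+\tfrac45\bigr)\ge d,\qquad\chi(N_i,W)=\chi(Q_1,\Phi_\gamma Q_i)\ge\rk\Phi_\gamma Q_i\ge d.\]

Assume $d>59$, and let $z\ne0$ be a vector in the fibre of $N_i$ at $o$. We claim that the maps $N_i\to W$ killing $z$ form a subspace of codimension at least $d/59$. They are the maps which extend to the elementary modification $N'\supset N_i$, of colength one, defined by $z$. Write $N'$ as a sum of semistable bundles of ranks $r_j$ and slopes $\mu(N_i)+\epsilon_j$. Then $\epsilon_j\ge0$ by stability of $N_i$, and $\sum r_j\epsilon_j=1$. None of these slopes equals $\mu(W)$, since $W$ is stable of rank $>59$. With $\mu=\mu(W)-\mu(N_i)>0$, Riemann--Roch gives the codimension as
\[\rk W\cdot\sum_jr_j\min(\mu,\epsilon_j)\ \ge\ \rk W\cdot\min(\mu,1)\ \ge\ d/59.\]

Let $N=N_1\oplus N_2$ and take $p$ maximal with $90\cdot2^p\le d/59$. The maps $N^{\oplus2^p}\to W$ killing a given line in the fibre at $o$ have codimension at least $d/59$. These lines form a variety of dimension $90\cdot2^p-1$. Hence a general map, which can be taken over $k_0$, is injective at $o$. Its dual $W^\vee\to(\Theta Q)^{\oplus2^p}$ is generically surjective, so it induces an injection on $\Hom(-,\Theta V)$, the sheaf $\Theta V$ being locally free. Applying $\Phi_\gamma\Theta^{-1}$ we obtain the required maps $f_j:Q\to Q_1\to H$.
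\end{proof}

Each machine below can store only finitely many of these substitutions. To deal with unbounded partial quotients we need explicit ones.

\begin{lemma}\label{long}
Let $\gamma_0$ be reduced and let $|n|\ge30$. For a suitable choice of $\Phi_{\gamma_0\sigma_n}$, two substitutions applied in succession carry $M(\Phi_{\gamma_0\sigma_n}V)$ to $M(V)$, for all bundles $V$ of slope in $I$. The first depends only on $\gamma_0$ and on the parity of $n$, and has $p=0$. The second is given by \emph{(\ref{explicit})} below. It has type $(\lceil\log(N+2)\rceil,\lfloor\log N\rfloor,0)$, where $N=|n|/2+O(1)$.
\end{lemma}

\begin{proof}
Let $\LL=\OO_E(2o)$, let $s,t$ be a $k_0$-basis of its sections, and let $\pi:E\to\mathbb P^1$ be the corresponding double cover. Take $n_0\in\{20,21\}$ with the parity of $n$, and put $\Phi=\Phi_{\gamma_0\sigma_{n_0}}$. If $n>0$ write $n=n_0+2N$ and take $\Phi_{\gamma_0\sigma_n}V=\Phi(V\otimes\LL^N)$. If $n<0$ write $n=n_0-2N-4$ and take $\Phi_{\gamma_0\sigma_n}V=\Phi(V\otimes\LL^{-N-2})[1]$.

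By (\ref{distortion}) the summands of $H=\Phi(Q\oplus Q\otimes\LL^{-1})$ have slopes in $I$. Put $\V=\pi_*(Q^\vee\otimes V)$. Lemma \ref{presentation}(a) gives the first substitution, which carries $M(\Phi_{\gamma_0\sigma_n}V)$ to $M_0\oplus M_1$, where
\[M_i=H^0(\V(N+i))\quad\text{if }n>0,\qquad M_i=H^1(\V(-N-2+i))\quad\text{if }n<0.\]
As operators we take the two projections, the $\lambda_a$ acting on $M_0$, and $s,t:M_0\to M_1$.

The second substitution acts on vectors $(y_i)_{0\le i<2^u}$ as follows, with the convention $y_{-1}=0$:
\begin{equation}\label{explicit}
\begin{aligned}
\delta:&\quad y_i\in M_0\ \ (i\le N),\qquad y_i=0\ \ (i>N),\\
&\quad ty_i=sy_{i+1}\quad(0\le i<N\text{ if }n>0;\ \ -1\le i\le N\text{ if }n<0);\\
\lambda'_a:&\quad(y_i)\mapsto(\lambda_ay_i);\qquad\qquad\iota:\quad(y^{(j)})_{0\le j<2^p}\mapsto\textstyle\sum_jy^{(j)}_j.
\end{aligned}
\end{equation}
Tensor $\V$ with the standard exact sequences on $\mathbb P^1$
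\begin{gather*}
0\to\OO\to\OO(N)^{\oplus N+1}\to\OO(N+1)^{\oplus N}\to0,\\
0\to\OO(-N-2)^{\oplus N+1}\to\OO(-N-1)^{\oplus N+2}\to\OO\to0.
\end{gather*}
The summands of $Q^\vee\otimes V\otimes\LL^{-1}$ are semistable of negative slope, so $H^0(\V(-1))=0$. Taking cohomology, we find that $z\mapsto(\xi_iz)_i$ is an isomorphism from $M(V)=H^0(\V)$ onto $\ker\delta$. Here $\xi_0,\dots,\xi_N$ is the monomial basis of $H^0(\OO(N))$, respectively of $H^1(\OO(-N-2))$. Moreover, since $H^0(\V(-1))=0$, the bundle $H^0(\V)\otimes\OO$ is a direct summand of $\V$. Hence $(z_j)\mapsto\sum\xi_jz_j$ is injective, which is condition (ii).
\end{proof}

\section{A universal system of linear equations}

From now on $A=E^g$. A \emph{system} is a matrix $U$ with entries in $\End(Q^\vee)^{\otimes g}$. It has \emph{width} $w$ if its rows and columns are indexed by the strings of $w$ bits. We view $U$ as a morphism between sums of copies of $(Q^\vee)^{\boxtimes g}$. Its kernel $\F_U$ is reflexive. Put $f_U=h^0_{\F_U}$. By (\ref{formula}) and the K\"unneth formula,
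\begin{equation}\label{kunneth}
f_U(x)=\min\ \frac{\dim\ker\bigl(U\text{ evaluated on }M(V_1)\otimes\dots\otimes M(V_g)\bigr)}{\rk V_1\cdots\rk V_g},
\end{equation}
where the $V_i$ run over the bundles of slope $x$ on $E$.

Let $Z(U)$ be the set of corners of $f_U$ in $I$. The functions $f_U$ are convex, so corners cannot cancel in a sum. Thus \emph{a block diagonal system has all the corners of each of its blocks}. Likewise, no corner is lost by adding zero rows or columns, or by tensoring with an identity matrix.

Fix a finite set of ring generators of $R$, containing $1$ and closed under change of sign. A \emph{label} is an element $c\,\lambda_{a_1}\otimes\dots\otimes\lambda_{a_g}$, with $c$ in this set.

\begin{definition}
A \emph{machine} $\MM$ is a nondeterministic Turing machine each of whose transitions carries a label. It has two binary tapes, whose ends it can detect: a \emph{main tape} of $w$ cells, and a one-sided \emph{work tape}, initially zero. It halts on reaching its unique accepting state. It is \emph{efficient} if, for every $w$ and every content of the main tape, every run halts within $w^{O(1)}$ steps and visits $O(\log w)$ cells of the work tape.

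An efficient machine defines a system $\MM_w$ of width $w$. Its entry $(z',z)$ is the sum, over the accepting runs which change the main tape from $z$ to $z'$, of the product of the labels along the run, later labels being written on the left.
\end{definition}

Nondeterministic choice produces sums of matrices, and consecutive execution produces products. In particular a machine can apply any fixed matrix with coefficients in $R$ to a given group of cells. Ordinary deterministic computations are performed with the label $1$.

We now define one sequence of systems which contains those of all efficient machines. Put $n=\lceil w^{1/4}\rceil$. A \emph{configuration} is a string of bits recording:
\begin{itemize}
\item a \emph{table}, with one bit for each of the $O(n^2)$ possible labelled transitions of a machine with states $1,\dots,n$, where $1$ is the initial state and $2$ is the accepting state;
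\item a state, the positions of the two heads, and a \emph{clock} of $n$ bits;
\item a work tape of $n$ cells and a main tape of $w$ cells.
\end{itemize}
Its length is $\widehat w=w+O(\sqrt w)$. A configuration is \emph{initial} if its state is $1$, the heads are on the first cells, and the clock and work tape are zero.

Let $\Delta$ send a configuration to the sum of its successors under the transitions marked in its table, multiplied by their labels, with the clock increased by one. We omit a successor if the clock overflows or a head leaves its tape, and $\Delta$ is zero on strings whose state or positions are out of range. Let $\Pi$ be the projection onto the initial configurations. Let $\Pi'$ send a configuration in the accepting state to the initial configuration with the same table and main tape, and send all others to zero. Define
\[U_w=1-\Pi-\Delta+\Pi',\qquad Z_w=Z(U_w).\]

\begin{lemma}\label{universal}
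\emph{(a)} If $\MM$ is efficient, then $Z(\MM_w)\subset Z_w$ for $w\gg0$.

\noindent\emph{(b)} One can write $U_w=\sum_{j=1}^m\pi_j\otimes\ell_j$, where $m=w^{O(1)}$, each $\ell_j$ is a label, and each $\pi_j$ is a tensor product of $\widehat w$ matrices of size $2\times2$ with entries $0,1$. Given $w,j,i$ in binary, $\ell_j$ and the $i$-th factor of $\pi_j$ can be computed in space $O(\log w)$.

\noindent\emph{(c)} $0\in Z_w$ for $w\gg0$.
\end{lemma}

\begin{proof}
(a) The table is never modified, so $U_w$ is block diagonal. For large $w$ consider the block given by the table of $\MM$. Because of the clock, $\Delta$ is nilpotent and $\Pi\Delta=0$. Also $\Pi\Pi'=\Pi'$. Hence the equation $U_wy=0$ is equivalent to
\[y=(1-\Delta)^{-1}\Pi y,\qquad\Pi'(1-\Delta)^{-1}\Pi y=0.\]
For large $w$ all runs of $\MM$ fit within the clock and the work tape, so $\Pi'(1-\Delta)^{-1}=\sum_i\Pi'\Delta^i$ acts on the initial configurations as $\MM_w$. Thus the kernel of this block is isomorphic to $\F_{\MM_w}$.

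(b) Write $\Delta$ as a sum with one term for each transition, each pair of head positions and each length of the carry in the clock. A nonzero term tests certain specified bits and replaces them by specified values. It is therefore a label times a tensor product of matrix units and identity matrices. Each of $1,\Pi,\Pi'$ is a single term, a bit being erased by $\left(\begin{smallmatrix}1&1\\0&0\end{smallmatrix}\right)$. Enumerating these terms requires only arithmetic on integers of $O(\log w)$ bits.

(c) Take the matrix $\delta$ of Lemma \ref{presentation}(a) for $H=\OO_E$, acting on the first factor of $E^g$. On $I$ its function is $\max(x,0)(14x+12)^{g-1}$, which has a corner at $0$. After padding to a square matrix, it is applied to the first cells of the main tape by an efficient machine. Now use (a).
\end{proof}

\section{Propagation of corners}

For a reduced matrix $\gamma$ put $\tau(\gamma)=\log d(\gamma)$. Fix $0<\epsilon<1$ and put $\eta=\epsilon/(2g+2)$. Let $B$ be sufficiently large in terms of $\eta$, and then $B'$ sufficiently large in terms of $\eta$ and $B$. We consider two kinds of \emph{letters}:
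\begin{itemize}
\item a \emph{short letter} is a reduced matrix $\gamma$ with $B\le d(\gamma)\le B(B'+1)$;
\item a \emph{long letter} is a reduced matrix, given with a decomposition $\gamma=\gamma_0\sigma_n$, where $\gamma_0$ is reduced, $d(\gamma_0)<B$ and $|n|>B'$.
\end{itemize}
Every letter maps $I$ into itself. There are $O(d)$ reduced matrices with a given $d$, so there are finitely many short letters and finitely many $\gamma_0$. For a long letter, $\tau(\gamma)=\log|n|+O_B(1)$. Hence Lemmas \ref{short} and \ref{long} attach to each letter one or two substitutions, whose types add up to a triple $(u,p,v)$ with
\begin{equation}\label{types}
u\le(1+\eta)\tau(\gamma),\qquad(1-\eta)\tau(\gamma)\le p\le\tau(\gamma),\qquad v\le\eta\tau(\gamma).
\end{equation}
Apart from those given by (\ref{explicit}), only finitely many substitutions occur.

An \emph{alphabet of rate} $\theta>0$ is either the set of all letters, with $\theta=2+\eta$, or a set of at most $B^\theta/2$ short letters. In both cases there is a prefix-free binary code in which $\gamma$ has length at most $\theta\tau(\gamma)$. In the second case use a code of fixed length. In the first case write integers in binary, preceded by a self-delimiting record of their length. A short letter is specified by $c,d$ and $O(1)$ further bits, which takes $2\tau+O(\log\tau)$ bits. A long letter is specified by $\gamma_0$, the sign and parity of $n$, and the integer $N$ of Lemma \ref{long}. This takes $\tau+O(\log\tau)+O_B(1)$ bits.

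The following is the main step of the construction.

\begin{proposition}\label{zoom}
Let $\AA$ be an alphabet of rate $\theta$. There is $w_0$ such that the following holds for all $w\ge w_0$. Let $\gamma_1,\dots,\gamma_k\in\AA$, put $\tau=\sum\tau(\gamma_j)$, and assume
\[\epsilon w\le\tau\le\frac w{\theta+2+\epsilon},\qquad w'\le w+(g-2-\theta-\epsilon)\tau.\]
Then $\gamma_1\cdots\gamma_k(Z_{w'})\subset Z_w$.
\end{proposition}

\begin{proof}
\emph{Step 1: composing the substitutions.} Let $\Gamma_1,\dots,\Gamma_l$ be the substitutions of $\gamma_1,\dots,\gamma_k$, in order. Let $(u_\nu,p_\nu,v_\nu)$ be their types and $(u,p,v)$ the sum of these. Put $\lambda_a^{(0)}=\lambda_a$. Define $\delta^{(\nu)}$, $\lambda_a^{(\nu)}$, $\iota^{(\nu)}$ by evaluating the matrices of $\Gamma_\nu$ on the operators $\lambda_a^{(\nu-1)}$. They are matrices over $\End(Q^\vee)$. Here and below, an operator is extended by the identity on the tensor factors which it does not involve.

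Let $V'$ be a bundle of slope in $I$ and let $V=\Phi_{\gamma_1}\cdots\Phi_{\gamma_k}V'$. By induction on $l$, the space
\[K(V)=\bigcap_\nu\ker\delta^{(\nu)}\subset\B^u\otimes M(V),\]
with the operators $\lambda_a^{(l)}$, is equivalent to $M(V')$. Moreover $\iota=\iota^{(1)}\cdots\iota^{(l)}$ embeds $\B^p\otimes K(V)$ into $\B^v\otimes M(V)$.

\emph{Step 2: a compressed system.} Put
\[e=\lfloor w-(\theta+2+(g+1)\eta)\tau-C_2\log w\rfloor,\]
where the constant $C_2$ will be fixed in Step 3. For large $w$ the hypotheses give $e\ge0$. Together with (\ref{types}) they also give
\[e+gp\ \ge\ w'+\eta\tau-O(\log w)\ \ge\ \widehat{w'},\]
because $\eta\tau\ge\eta\epsilon w$ and $w'\le gw$. Tensor $U_{w'}$ with an identity matrix to obtain a system $U$ of width $e+gp$. Divide its bits into one group of $e$ bits and $g$ groups of $p$ bits. By Lemma \ref{universal}(b),
\[U=\sum_{j=1}^mc_j\,\pi_{j,0}\otimes\bigotimes_{i=1}^g\bigl(\pi_{j,i}\otimes\lambda_{a(j,i)}\bigr).\]

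Let $V_1',\dots,V_g'$ be bundles of slope $x\in I$, and let $V_1,\dots,V_g$ be their transforms as in Step 1. Put $Y_i=\B^v\otimes M(V_i)$. On $\B^{p+u}\otimes M(V_i)$ consider the operators
\[\omega_{j,i}=\pi_{j,i}\otimes\lambda^{(l)}_{a(j,i)}\quad(j\ge1),\qquad\omega_{0,i}=1.\]
They preserve $\B^p\otimes K(V_i)$. For $0\le j\le m$ and $1\le i\le g$ introduce an unknown
\[y_{j,i}\in\B^e\otimes Y_1\otimes\dots\otimes Y_{i-1}\otimes\bigl(\B^{p+u}\otimes M(V_i)\bigr)\otimes Y_{i+1}\otimes\dots\otimes Y_g.\]
Note that the large factor $\B^{p+u}$ occurs only once in each unknown. Write $\delta_i^{(\nu)}$ and $\iota_i$ for the operators acting on the $i$-th factor, and let $U'$ be the system
\begin{align}
\delta_i^{(\nu)}y_{j,i}&=0&&\text{for all }j,i,\nu,\label{e1}\\
\iota_1y_{j,1}&=\iota_1y_{0,1}&&\text{for all }j,\label{e2}\\
\iota_{i+1}y_{j,i+1}&=\iota_i\,\omega_{j,i}\,y_{j,i}&&\text{for all $j$ and }i<g,\label{e3}\\
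\textstyle\sum_{j\ge1}c_j\,\pi_{j,0}\,\iota_g\,\omega_{j,g}\,y_{j,g}&=0.\label{e4}
\end{align}
Its matrix does not depend on the $V_i$.

By (\ref{e1}) and (\ref{e3}) for $j=0$, the vector $\iota_iy_{0,i}$ is independent of $i$, and lies in the image of $\B^p\otimes K(V_i)$ in each factor. It is therefore the image of a unique
\[z\in\B^e\otimes\bigotimes_{i=1}^g\bigl(\B^p\otimes K(V_i)\bigr).\]
Conversely, by injectivity of the $\iota_i$, every such $z$ determines a unique solution of (\ref{e1})--(\ref{e3}). Namely, $y_{j,i}$ is obtained from $\omega_{j,i-1}\cdots\omega_{j,1}z$ by applying $\iota$ in all factors but the $i$-th. Now each $K(V_i)$ is equivalent to $M(V_i')$, and each term of $U$ contains exactly one operator $\lambda_a$ from each factor. So (\ref{e4}) says precisely that $z$ lies in the kernel of $U$ evaluated on $\bigotimes M(V_i')$.

Let $\gamma=\gamma_1\cdots\gamma_k$ have bottom row $(c,d)$. By (\ref{kunneth}) and continuity,
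\[f_{U'}(\gamma(x))=(cx+d)^{-g}f_U(x)\qquad(x\in I).\]
Hence $\gamma(Z_{w'})\subset Z(U')$.

\emph{Step 3: a machine producing $U'$.} We describe an efficient machine $\MM$, depending only on $\AA$, such that every system $U'$ as above is a block of $\MM_w$, up to padding. By Lemma \ref{universal}(a) this will conclude the proof. The main tape is divided into:
\begin{itemize}
\item a self-delimiting \emph{header}, containing $k$, $w'$, $e$ and the codes of $\gamma_1,\dots,\gamma_k$;
\item a field of $O(\log w)$ bits for the name of an unknown or of an equation;
\item a field of $e$ bits, $g$ fields of $v$ bits, and a single field of $p+u+1$ bits.
\end{itemize}
Fields which are not in use are set to zero. By (\ref{types}) the total length is at most
\[e+(\theta+2+(g+1)\eta)\tau+O(\log w).\]
This is at most $w$ for a suitable $C_2$. Any remaining cells are left untouched.

The machine rejects unless the tape begins with a well formed header for which the fields fit, $w'\le gw$ and $\widehat{w'}\le e+gp$. It never changes the header, so $\MM_w$ is block diagonal. It also rejects unless the other fields describe a coordinate of an unknown $y_{j,i}$. It then chooses nondeterministically an occurrence of this unknown in (\ref{e1})--(\ref{e4}), applies the corresponding operator with its sign, writes the name of the equation, and accepts. The block of our header is thus $U'$, padded with zeros and tensored with an identity matrix.

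It remains to check that the operators can be applied efficiently. The positions of the subfields belonging to $\Gamma_\nu$ are found by scanning the header with a bounded number of counters. Each matrix of $\Gamma_\nu$ has the form $\sum_aS_a\otimes\lambda_a$, with scalar matrices $S_a$ and a bounded number of terms. To apply $\delta^{(\nu)}$, $\iota^{(\nu)}$ or $\lambda_b^{(\nu)}$ in the $i$-th factor, the machine chooses $a$, applies $S_a$ to the subfields of $\Gamma_\nu$, and goes on to apply $\lambda_a^{(\nu-1)}$ in the same way. On reaching level $0$ it performs a transition labelled by $\lambda_a$ in the $i$-th factor and by the identity in the others. During this descent it needs to remember only the current pair $(\nu,a)$.

For the finitely many substitutions not of the form (\ref{explicit}), the matrices $S_a$ are built into the machine. For (\ref{explicit}), applying them amounts to comparing a binary field with another field or with the integer $N$ in the header, adding or subtracting $1$, and setting or erasing bits. All of this is done in place with a bounded number of counters.

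The operator $\iota$ requires one further loop over $\nu$. Finally, by Lemma \ref{universal}(b), the machine can compute $c_j$ and $a(j,i)$, and can apply the $\pi_{j,i}$ one bit at a time. Altogether it uses a bounded number of nested loops of polynomial length, with counters of $O(\log w)$ bits. Hence it is efficient.
\end{proof}

\section{Large critical sets}

\noindent\textbf{Continued fractions.} Let $x=x_0\in(-\frac12,\frac12)$ be irrational. Its expansion to the nearest integer is defined by $x_{i-1}=\sigma_{n_i}(x_i)$, with $|x_i|<\frac12$ and $|n_i|\ge2$.

Every product $\gamma$ of consecutive matrices $\sigma_{n_i}$ is reduced. Indeed, right multiplication by $\sigma_n$ changes the bottom row $(c,d)$ into $\pm(d,nd-c)$. So it preserves the inequality $|c|<d$ and strictly increases $d$, by a factor at most $|n|+1$. Moreover, if $|n_i|=2$ then $x_i$ has the sign of $n_i$. Hence if $y\in[-\frac12,\frac12]$ is zero or has the sign of $x_i$, then $\sigma_{n_i}(y)$ lies in $[-\frac12,\frac12]$ and has the sign of $x_{i-1}$. This gives $|\gamma(0)|\le\frac12$.

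Cut the sequence $\sigma_{n_1},\sigma_{n_2},\dots$ into blocks, ending a block as soon as its product has $d\ge B$. The products $\gamma_1,\gamma_2,\dots$ of the blocks are letters, and $\gamma_1\cdots\gamma_k(0)\to x$ by (\ref{distortion}).

\begin{proof}[Proof of Theorem \ref{B}(2)]
Since $(\kappa-2)/(g-4)<\frac14$, we can choose $\epsilon$ so small that $\beta=g-4-3\epsilon>0$ and
\begin{equation}\label{choice}
\epsilon+(\kappa-2)(1+\epsilon)\Bigl(\frac1\beta+\epsilon\Bigr)<\frac1{4+2\epsilon}.
\end{equation}
Take the alphabet of all letters, with $\log B\ge1/\epsilon$. Let $x\in D(\kappa,\rho)\cap(-\frac12,\frac12)$, let $\gamma_1,\gamma_2,\dots$ be its letters, and put $T_k=\sum_{j\le k}\tau(\gamma_j)$. For reduced matrices $d(\gamma\gamma')\le2d(\gamma)d(\gamma')$, so $\log d(\gamma_1\cdots\gamma_k)\le(1+\epsilon)T_k$.

If $\gamma=\sigma_{n_1}\cdots\sigma_{n_i}$ and $d=d(\gamma)$, then (\ref{distortion}) gives
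\[\rho\, d^{-\kappa}\le|x-\gamma(0)|\le\frac4{|n_{i+1}|\,d^2}.\]
Applying this to the last partial quotient of $\gamma_{k+1}$, we obtain
\begin{equation}\label{growth}
\tau(\gamma_{k+1})\le(\kappa-2)(1+\epsilon)T_k+C,
\end{equation}
with $C$ independent of $x$ and $k$.

Let $W$ be a large integer, independent of $x$. Put $k_0=0$. Given $k_i$, put $w_i=W+\lfloor\beta T_{k_i}\rfloor$, and let $k_{i+1}$ be the first index such that $\tau:=T_{k_{i+1}}-T_{k_i}\ge\epsilon w_i$. Since $T_{k_i}\le w_i/\beta$, inequalities (\ref{growth}) and (\ref{choice}) give
\[\tau\le\epsilon w_i+(\kappa-2)(1+\epsilon)\Bigl(\frac{w_i}\beta+\epsilon w_i\Bigr)+C\le\frac{w_i}{4+2\epsilon}.\]
Also $w_{i+1}\le w_i+\beta\tau+1\le w_i+(g-4-2\epsilon)\tau$. As $\theta\le2+\epsilon$, Proposition \ref{zoom} applies and yields
\[\gamma_{k_i+1}\cdots\gamma_{k_{i+1}}(Z_{w_{i+1}})\subset Z_{w_i}.\]
By Lemma \ref{universal}(c) we conclude that $\gamma_1\cdots\gamma_{k_i}(0)\in Z_W$ for every $i$. These points converge to $x$. So $\F_{U_W}$ has the required property on $(-\frac12,\frac12)$. For a general interval $J$, take a finite direct sum of its twists by powers of $L$.
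\end{proof}

The first assertion of Theorem \ref{B} follows from (1) and (2). Indeed every rational $x$ is a critical point for a bundle of slope $-x$ on $E$, and dimension one reduces to dimension two by taking the exterior product with a skyscraper sheaf.

\begin{proof}[Proof of Theorem \ref{A}(2)]
Fix $\kappa$ with $2<\kappa<\frac94$. The set $J\smallsetminus D(\kappa,\rho)$ has measure at most $C\rho\sum_qq^{1-\kappa}$, which tends to zero with $\rho$. Apply Theorem \ref{B}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $g\in\{3,4\}$. For $n\ge10$ put $\epsilon_n=1/n$ and $\theta_n=g-2-2\epsilon_n<2$.

For large $B$ there are at least $B^2/C$ reduced fractions $b/d\in[-\frac12,\frac12]$ with $B\le d\le2B$, and their mutual distances are at least $(2B)^{-2}$. Each of them is $\gamma(0)$ for a reduced matrix $\gamma$, and $\gamma(I)$ lies within $2B^{-2}$ of it. So for $B_n$ large, with $B_n\to\infty$, there is an alphabet $\AA_n$ of rate $\theta_n$, relative to $\epsilon_n$, with the following properties. It consists of $\lfloor B_n^{\theta_n}/2\rfloor$ matrices with $B_n\le d\le2B_n$, and the intervals $\gamma(I)$, $\gamma\in\AA_n$, have mutual distances at least $B_n^{-2}$.

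If $w$ is large in terms of $n$, every word of length $\lceil\epsilon_nw/\log B_n\rceil$ in $\AA_n$ satisfies the hypotheses of Proposition \ref{zoom} with $w'=w+1$. Apply this successively to $w=W,W+1,\dots$, with $W$ large, letting $n$ tend to infinity sufficiently slowly. We obtain a sequence $n_k\to\infty$, which we may take so that $\log B_{n_{k+1}}=o(k)$, with the following property. For every choice of $\gamma_k\in\AA_{n_k}$, the point $\gamma_1\cdots\gamma_k(0)$ lies in $Z_W$ for infinitely many $k$. Hence the critical set of $f_{U_W}$ contains the Cantor set
\[\Lambda=\bigcap_k\ \bigcup_{\gamma_j\in\AA_{n_j}}\gamma_1\cdots\gamma_k(\overline I).\]

A letter of $\AA_n$ has derivative at least $(4B_n)^{-2}$ on $I$. So the intervals of level $k$ are separated by gaps of length at least $r_k=\prod_{j\le k}(4B_{n_j})^{-2}$. Give all intervals of the same level equal mass. A set of diameter in $[r_{k+1},r_k)$ meets at most one interval of level $k$. The mass distribution principle then gives
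\[\dim_H\Lambda\ \ge\ \liminf_{k\to\infty}\frac{\sum_{j\le k}\log\#\AA_{n_j}}{2\sum_{j\le k+1}\log(4B_{n_j})}=\frac{g-2}2.\qedhere\]
\end{proof}

\begin{remark}
The same functions occur as continuous rank functions of line bundles in the sense of \cite{bps}. Given a nonzero reflexive sheaf $\F$ on $A$, let $X$ be a resolution of the main component of $\mathbb P(\F)$, let $a:X\to A$ be the projection, and let $M$ be the pullback of the tautological line bundle. Then $a_*M$ is torsion-free, contains $\F$, and agrees with $\F$ in codimension one. Hence $a_*M=\F$, and the continuous rank function of $M$ is $h^0_\F$.
\end{remark}

\end{document}
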